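\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\dist}{\operatorname{dist}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\begin{document}

\title{Limiting configurations of solutions to Hitchin's equations in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Hitchin's equations on a compact Riemann surface along a ray of Higgs bundles $(E,t\theta)$, where $\theta$ is generically regular semisimple. As $t\to\infty$, the solutions become abelian away from a finite set. Their convergence was known in rank two, and for special classes of Higgs bundles in higher rank. In this article, we prove that they converge in every rank, whatever the singularities of the spectral curve. We also determine the limit: its parabolic weights are given by a convex minimisation problem in the Bruhat--Tits building of $GL_n$.
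\end{abstract}

\section{Introduction}

In \cite{Hi}, Hitchin obtained a set of gauge-theoretic equations on a Riemann surface by dimensional reduction of the anti-self-duality equation. Their moduli space is not compact, as the Higgs field can be arbitrarily large. A basic problem about its ends is to find the limit of the solutions when the Higgs field is multiplied by a large constant.

Let $X$ be a compact connected Riemann surface, and let $(E,\theta)$ be a polystable Higgs bundle over $X$ of rank $n\geq2$ and degree zero. By \cite{Hi} and \cite{S1}, for each $t>0$ there is a Hermitian metric $h_t$ on $E$, unique up to automorphisms of $(E,\theta)$, such that
\begin{equation}
F_{h_t}+t^2[\theta,\theta^{*_{h_t}}]=0. \label{eq:H}
\end{equation}
We assume throughout that $\theta$ is {\it generically regular semisimple}, that is, its eigenvalues are distinct outside a finite set. Equivalently, the spectral curve is reduced. We write $Z$ for the set of points at which two eigenvalues coincide. Over $X\setminus Z$, there is a decomposition $E=\bigoplus E_\alpha$ indexed by the irreducible components of the spectral curve.

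A {\it limiting configuration} is a flat metric on $E|_{X\setminus Z}$ for which the eigenlines of $\theta$ are orthogonal. The notion is due to Mazzeo, Swoboda, Weiss and Witt \cite{MSWW}, who treated rank two with smooth spectral curve. Mochizuki proved the following.

\begin{theorem}[\cite{M}]
On compact subsets of $X\setminus Z$, the curvature of $h_t$ decays exponentially as $t\to\infty$, and the eigenlines of $\theta$ become orthogonal. If $n=2$, then $h_t$ converges, after rescaling the summands $E_\alpha$, to an explicit limiting configuration.
\end{theorem}

The first assertion leads to limits along subsequences in any rank. Such a limit is determined by its growth rates at the points of $Z$, the {\it parabolic weights}. The difficulty is to identify them, since they are produced near $Z$, where the curvature concentrates. In higher rank, this was done by Collier and Li \cite{CL} for certain cyclic Higgs bundles, and by Fredrickson \cite{F} for generic ones. The most general result we know is that of Mochizuki and Szab\'o \cite{MS}. It covers the Higgs bundles induced by a line bundle on the normalisation of the spectral curve, and those with a non-degenerate symmetric pairing. For a general Higgs bundle of rank at least three with singular spectral curve, neither the convergence nor the weights were known, as far as we are aware. See \cite{HMNW} for the role of singular spectral curves in compactifying the moduli space in rank two.

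In this article, we settle both questions.

\begin{theorem}\label{th:main}
Let $(E,\theta)$ be a polystable, generically regular semisimple Higgs bundle of degree zero and of any rank. Then there are a limiting configuration $h_\infty$ and automorphisms $g_t=\bigoplus b_\alpha(t)\,\mathrm{id}_{E_\alpha}$ of $(E,\theta)|_{X\setminus Z}$, with $b_\alpha(t)>0$ constant on $X$, such that $g_t^*h_t$ converges to $h_\infty$ as $t\to\infty$, in the $C^\infty$-topology on compact subsets of $X\setminus Z$.
\end{theorem}

Some definitions are needed to describe $h_\infty$. We say that $\theta$ is {\it split} if its eigenvalues are single-valued one-forms on $X$. This always holds on a finite Galois cover, and \eqref{eq:H} is preserved by pull-back. So suppose that $\theta$ is split, and let $L_1,\dots,L_n\subset E$ be the holomorphic line subbundles which extend the eigenlines.

Fix $p\in Z$, a coordinate $z$ centred at $p$, and local generators $v_i$ of $L_i$. Let $K$ be the field of germs of meromorphic functions at $p$, and $V$ the $K$-vector space of germs of meromorphic sections of $E$. A {\it norm} on $V$, written additively, is a function $x:V\to\R\cup\{\infty\}$ such that
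$$x\Big(\sum a_je_j\Big)=\min_j\big(\ord a_j+x(e_j)\big)$$
for some basis $\{e_j\}$, which is said to {\it split} $x$. Any two norms are split by a common basis, and their distance is given by $d(x,x')^2=\sum_j(x(e_j)-x'(e_j))^2$. For $A\in\mathrm{End}\,V$, put $x(A)=\inf_{v\neq0}(x(Av)-x(v))$. We denote by $x_0$ the norm which is split by a holomorphic frame of $E$ and vanishes on that frame.

Write $\theta=\frac12f\,dz/z$ and $fv_i=\lambda_iv_i$. Put $u_0=0$, and let $u_1<\dots<u_m$ be the distinct values of the positive integers $\ord(\lambda_i-\lambda_j)$, $i\neq j$. For $0\leq k\leq m$, let $\mathcal P_k$ be the partition of $\{1,\dots,n\}$ in which $i$ and $j$ lie in the same block if $\ord(\lambda_i-\lambda_j)>u_k$. Thus $\mathcal P_0$ has one block and $\mathcal P_m$ has $n$. For a block $S$, let $\pi_S$ be the corresponding spectral projection of $f$, and let $\lambda_S$ be one of the $\lambda_i$ with $i\in S$. We define
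$$M_k=\sum_{S\in\mathcal P_k}(f-\lambda_S)\pi_S,\qquad
\mathcal C_k=\{x\mid x(M_k)\geq u_k,\ x(\pi_S)\geq0\text{ for all }S\in\mathcal P_k\}.$$

\begin{definition}\label{def:w}
For $\gamma\in\R^n$, let $(x_1,\dots,x_m)\in\mathcal C_1\times\dots\times\mathcal C_m$ be the minimiser of
$$J_\gamma=\sum_{k=1}^m\frac{d(x_{k-1},x_k)^2}{2(u_k-u_{k-1})}-\sum_{i=1}^n\gamma_i\,x_m(v_i).$$
It exists and is unique by Lemma \ref{lem:convex}. We put $w_{p,i}(\gamma)=x_m(v_i)-u_m\gamma_i$.
\end{definition}

\begin{theorem}\label{th:weights}
Suppose in addition that $\theta$ is split. Then the equations
\begin{equation}
\sum_{p\in Z}w_{p,i}(\gamma)=-\deg L_i,\qquad i=1,\dots,n, \label{eq:deg}
\end{equation}
have a solution $\gamma\in\R^n$, and all solutions give the same numbers $w_{p,i}=w_{p,i}(\gamma)$. The limit $h_\infty$ is the orthogonal sum of flat metrics on the $L_i|_{X\setminus Z}$ such that $\log|v_i|-w_{p,i}\log|z|$ is bounded near each $p\in Z$.
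\end{theorem}

These conditions fix the metric on each $L_i$ up to a constant factor. In the irreducible case, the answer is local.

\begin{corollary}\label{cor:irr}
Suppose that the spectral curve is irreducible, and normalise $h_t$ so that $\det h_t$ is independent of $t$. Then $h_t$ itself converges on $X\setminus Z$. On a Galois cover which splits $\theta$, the weights of the limit are $w_{p,i}(0)$. In particular, they depend only on the germ of $(E,\theta)$ at the given point.
\end{corollary}

We do not treat non-reduced spectral curves, and we give no rate of convergence. Section \ref{sec:eq} collects some properties of the equations. In Section \ref{sec:main}, we reduce the results above to a statement about subsequences, which is proved in Section \ref{sec:proof}. Appendix \ref{app:norms} deals with the minimisation problem, and Appendix \ref{app:ex} gives examples.

We close this section with the heuristic behind Definition \ref{def:w}. It has a parallel in Tanaka's work \cite{Ta} on the Vafa--Witten equations, which builds on the analysis of Taubes (see also \cite{T}). There, a diverging Higgs field has a normalised limit with commuting components, and this forces the limiting connection to be locally reducible away from a closed set. That set has zero capacity, and, as the curvature is assumed not to concentrate, the reduction extends across it.

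Here the curvature does concentrate, and a similar reduction occurs at every scale around $Z$. On the circle $|z|=t^{-1/u}$, the difference $t(\lambda_i-\lambda_j)$ is large exactly when $\ord(\lambda_i-\lambda_j)<u$. So for $u_k<u<u_{k+1}$ the solution should split into the blocks of $\mathcal P_k$, with $tM_k$ bounded. If we write $|v|_{h_t}\approx|z|^{x_u(v)}$ on this circle, these are convex constraints on the norm $x_u$. The zero capacity of a point appears in the fact that the annuli between the circles $|z|=t^{-1/u_k}$ have modulus of order $\log t$. On this scale, a flat metric on an annulus is a geodesic $u\mapsto x_u$, and only the constraints bend the path. Thus one expects the path of least energy which starts at $x_0$ and passes through the sets $\mathcal C_k$.

The proof compares $h_t$ with a metric built from this path. It uses the functional and the comparison inequalities of Donaldson \cite{D} and Simpson \cite{S1}, \cite{S2}, and a Kempf--Ness argument of the kind found in \cite{Ki} and \cite{KLM}. Buildings entered the asymptotic study of Higgs bundles in \cite{KNPS}, where they describe the growth of the monodromy. The building used here is a different one, attached to the local field at $p$.

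\section{Hitchin's equations on Riemann surfaces}\label{sec:eq}

In this section, we put the equations in local form and record the standard inequalities that we need.

\paragraph{Equations.}
In a holomorphic coordinate $\zeta$, write $\theta=\frac12f\,d\zeta$ and $\Delta=4\partial_\zeta\partial_{\bar\zeta}$. Near a point of $Z$ we mostly take $\zeta=\log z$, so that $f$ has the same meaning as above. We identify a metric with its matrix in a holomorphic frame, and put $R(h)=4\partial_{\bar\zeta}(h^{-1}\partial_\zeta h)$. Then \eqref{eq:H} reads
\begin{equation}
R(h)=t^2[f,f^*]. \label{eq:H2}
\end{equation}
In particular, $\det h_t$ is flat. We write $|A|^2=\tr AA^*$, and $\|A\|$ for the operator norm. The function
$$D(h)=|f|_h^2-\sum_i|\lambda_i|^2\geq0$$
measures the failure of $f$ to be normal. It does not change when a scalar is added to $f$. Both $R(h)$ and $D(h)$ transform as densities, so their integrals do not depend on the coordinate.

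\paragraph{Comparison of two metrics.}
Two Hermitian forms are related by $h=\tilde he^s$, with $s$ self-adjoint for both. Then $|s|=\dist(h,\tilde h)$ is their distance in a symmetric space of non-positive curvature. Hence, for fixed $\tilde h$, the map $h\mapsto s$ is $1$-Lipschitz. In an orthonormal eigenbasis of $s$, the squared norm of an endomorphism $A$ with respect to $\tilde he^{rs}$ is $\sum|A_{jl}|^2e^{r(s_j-s_l)}$. Therefore
\begin{equation}
r\mapsto|A|^2_{\tilde he^{rs}}\ \text{ is log-convex, with derivative }\tr([A,A^*]s), \label{eq:logconv}
\end{equation}
where the adjoint is taken with respect to $\tilde he^{rs}$. When $h$ and $\tilde h$ vary,
\begin{equation}
\tfrac12d|s|^2=\tr\big(s(h^{-1}dh-\tilde h^{-1}d\tilde h)\big). \label{eq:first}
\end{equation}

\begin{lemma}\label{lem:bochner}
If $h=\tilde he^s$ solves \eqref{eq:H2} and $\tilde h$ is smooth, then
$$\tfrac12\Delta|s|^2\geq\big|\nabla|s|\big|^2-\tr(R(\tilde h)s)-t^2D(\tilde h).$$
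\end{lemma}

\begin{proof}
Apply $4\partial_{\bar\zeta}$ to the $(1,0)$-part of \eqref{eq:first}. This gives
$$\tfrac12\Delta|s|^2=\tr\big((R(h)-R(\tilde h))s\big)+4\sum_{j,l}\frac{e^{s_j-s_l}-1}{s_j-s_l}\,|(\partial_{\bar\zeta}s)_{jl}|^2,$$
the quotient being $1$ if $s_j=s_l$. The terms with $j=l$ dominate $|\nabla|s||^2$. By \eqref{eq:logconv}, $\tr(R(h)s)\geq t^2(D(h)-D(\tilde h))\geq-t^2D(\tilde h)$.
\end{proof}

\paragraph{Subharmonic functions.}
A holomorphic section $v$ satisfies $\Delta\log|v|^2\geq\langle R(h)v,v\rangle/|v|^2$. If $h$ solves \eqref{eq:H2} and $fv=\lambda v$, it follows that
\begin{equation}
\Delta\log|v|^2\geq t^2\,|(f^*-\bar\lambda)v|^2/|v|^2\geq0. \label{eq:sub}
\end{equation}
The same applies to a direct sum of copies of $\mathrm{End}\,E$. Thus $\log\sum|A_a|^2$ is subharmonic whenever the $A_a$ are holomorphic endomorphisms commuting with $f$.

\paragraph{Spectral projections.}

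\begin{lemma}\label{lem:proj}
Suppose that, at some point, the eigenvalues of $f$ indexed by $S$ lie within $\rho/2$ of $\lambda_S$, and the others lie at distance at least $2\rho$ from $\lambda_S$. Put $a=\sqrt{D(h)}/\rho$. Then, with $C$ depending only on $n$,
$$\|\pi_S\|\leq1+Ca(1+a)^{n-2},\qquad\|(f-\lambda_S)\pi_S\|\leq C\rho(1+a)^{n-1}.$$
\end{lemma}

\begin{proof}
In a suitable orthonormal basis, $f=f_0+f_1$ with $f_0$ diagonal and $f_1$ strictly upper triangular. Then $|f_1|^2=D(h)$, and
$$(\lambda-f)^{-1}=\sum_{j=0}^{n-1}\big((\lambda-f_0)^{-1}f_1\big)^j(\lambda-f_0)^{-1}.$$
Integrate this, and its product with $\lambda-\lambda_S$, over the circle $|\lambda-\lambda_S|=\rho$. The term $j=0$ contributes an orthogonal projection to $\pi_S$.
\end{proof}

\paragraph{Donaldson's functional.}
There is a functional $\mathcal M$ on the space of metrics on $E$ with first variation $-\int_X\tr(R(h)h^{-1}\dot h)$ (see \cite{D}, \cite{S1}). We normalise it by $\mathcal M(h_1)=0$, and put $\mathcal M_t=\mathcal M+t^2\int_XD$. Along $he^{rs}$, the second derivative of $\mathcal M_t$ is
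\begin{equation}
\int_X\big(4|\partial_{\bar\zeta}s|^2+t^2|[f,s]|^2\big), \label{eq:second}
\end{equation}
with norms taken in $he^{rs}$. Hence $\mathcal M_t$ is convex along these paths, and $h_t$ minimises it.

\section{Proof of the main theorems}\label{sec:main}

In this section, we derive the results of the Introduction from Theorem \ref{th:sub} below.

Suppose that $\theta$ is split. The stable summands of $(E,\theta)$ have different eigenvalues, so they are pairwise non-isomorphic. They are orthogonal for $h_t$, and $h_t$ is unique up to a constant factor on each of them. We say that the family $h_t$ is {\it normalised} if its determinant on each summand is independent of $t$.

Fix an area form on $X$ and smooth metrics $\kappa_i$ on the $L_i$. Write $h_t|_{L_i}=e^{2\psi_{i,t}}\kappa_i$, and let $c_i(t)$ be the mean value of $\psi_{i,t}$. Over $X\setminus Z$, put
$$g_t=\bigoplus_ie^{-c_i(t)}\mathrm{id}_{L_i},\qquad\hat h_t=g_t^*h_t.$$
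Note that $\hat h_t$ does not depend on the constant factors in $h_t$. Given real numbers $\ell=(\ell_{p,i})$ with $\sum_p\ell_{p,i}=-\deg L_i$, there is a unique limiting configuration $h(\ell)=\bigoplus e^{2\psi_i}\kappa_i$ such that $\psi_i$ has mean value zero and $\psi_i-\ell_{p,i}\log|z|$ is bounded near each $p\in Z$. We write $\tau=\log t$.

\begin{theorem}\label{th:sub}
Suppose that $\theta$ is split and $h_t$ is normalised. Then every sequence $t\to\infty$ has a subsequence along which $-c_i(t)/\tau$ converges to a number $\gamma_i$ for each $i$, and the following hold.
\begin{itemize}
\item $\sum_i\gamma_i=0$, and $\gamma$ solves \eqref{eq:deg}.
\item $\hat h_t$ converges to $h(w(\gamma))$ in $C^\infty$ on compact subsets of $X\setminus Z$.
\end{itemize}
\end{theorem}

\noindent{\it Proof of Theorems \ref{th:main} and \ref{th:weights}, assuming Theorem \ref{th:sub}.}
First let $\theta$ be split. Theorem \ref{th:sub} gives a solution of \eqref{eq:deg}. If $\gamma$ and $\gamma'$ are two solutions, then Lemma \ref{lem:convex} gives
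$$\sum_{p\in Z}\frac{|w_p(\gamma)-w_p(\gamma')|^2}{u_m(p)}\leq-\Big\langle\sum_{p\in Z}\big(w_p(\gamma)-w_p(\gamma')\big),\,\gamma-\gamma'\Big\rangle=0.$$
So the weights are the same for all solutions. All the subsequential limits in Theorem \ref{th:sub} therefore coincide, and $\hat h_t$ converges as $t\to\infty$.

In general, let $X'\to X$ be the Galois cover, branched only over $Z$, defined by the monodromy of the eigenvalues. The pull-back of $(E,\theta)$ is split, and it is polystable since the pull-back of $h_t$ solves \eqref{eq:H}. Choose the area form and the $\kappa_i$ compatibly with the Galois action. Then $c_i(t)$ depends only on the orbit of $i$, that is, on the irreducible component of the spectral curve. Hence $g_t$, $\hat h_t$ and the limit descend to $X\setminus Z$. \qed

\medskip
\noindent{\it Proof of Corollary \ref{cor:irr}.}
There is only one factor $b(t)$. It has a positive limit, because $\det h_t$ is fixed and $\det(g_t^*h_t)$ converges. Thus $h_t$ converges. On $X'$, the determinants of $h_t$ and $h_1$ on a stable summand differ by a constant factor. The Galois group permutes the summands transitively, so these factors are equal, and their product is $1$. Hence the pulled-back family is normalised. The $\gamma_i$ in Theorem \ref{th:sub} are equal and have sum zero, so $\gamma=0$. \qed

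\section{Proof of Theorem \ref{th:sub}}\label{sec:proof}

In this section, $\theta$ is split, $h_t$ is normalised, and $t$ is large. The letters $C$ and $c$ denote positive constants independent of $t$. Proposition \ref{prop:apriori} gives a priori bounds, and Proposition \ref{prop:abelian} produces an abelian limit with some weights $\ell$. Proposition \ref{prop:neck} is the main step, and it leads to $\ell=w(\gamma)$.

\begin{proposition}\label{prop:apriori}
We have $\sup_X\dist(h_t,h_1)\leq C\tau$ and $t^2\int_XD(h_t)\leq C\tau$.
\end{proposition}

\begin{proof}
We first construct a test metric $h^0_t$. Near $p\in Z$, the theory of elementary divisors gives a holomorphic frame $\{e_j\}$ of $E$ and integers $m_j\geq0$ such that $\{z^{m_j}e_j\}$ is a frame of $\bigoplus L_i$. Let $h'$ be the metric for which $\{t^{-m_j}e_j\}$ is orthonormal. In this frame and in the coordinate $tz$, the metric $\bigoplus\kappa_i$, its inverse and its derivatives are bounded on $1\leq|tz|\leq2$. Let $h_t^0$ be $h'$ on $|tz|\leq1$, be $\bigoplus\kappa_i$ outside the discs $|tz|\leq2$, and be a convex combination of the two in between, formed with a fixed cut-off function of $|tz|$.

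The endomorphism $\theta/dz$ preserves both $E$ and $\bigoplus L_i$. So its $(j,l)$-entry in the frame $\{e_j\}$ vanishes to order at least $\max(0,m_j-m_l)$, and its $h'$-norm is bounded on $|tz|\leq2$. Let $\chi_t$ be the characteristic function of the union of these discs. With respect to the fixed area form, we get
$$|R(h^0_t)|+t^2D(h_t^0)\leq C(1+t^2\chi_t),\qquad\dist(h^0_t,h_1)\leq C\tau.$$
By convexity, $\mathcal M(h^0_t)\leq\|R(h_t^0)\|_{L^1}\sup\dist(h^0_t,h_1)\leq C\tau$. Since $h_t$ minimises $\mathcal M_t$,
\begin{equation}
\mathcal M_1(h_t)+(t^2-1)\int_XD(h_t)\leq\mathcal M_t(h^0_t)\leq C\tau. \label{eq:upper}
\end{equation}
As $\mathcal M_1(h_t)\geq\mathcal M_1(h_1)\geq0$, the second assertion follows.

By Lemma \ref{lem:bochner}, the function $\phi=(1+\dist(h_t,h_t^0)^2)^{1/2}$ satisfies $\Delta\phi\geq-C(1+t^2\chi_t)$. The Green's function of $X$ has a logarithmic pole, so $\sup\phi\leq C\|\phi\|_{L^1}+C\tau$. Write $h_t=h_1e^s$ and $\Sigma=\sup|s|$. Then
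\begin{equation}
\Sigma\leq C\|s\|_{L^2}+C\tau. \label{eq:supL2}
\end{equation}
We may assume that $\Sigma\geq2$. The holomorphic endomorphisms commuting with $\theta$ are spanned by the projections onto the stable summands. By the normalisation, $s$ is $L^2$-orthogonal to them. Hence \eqref{eq:second} and the Poincar\'e inequality show that the second derivative of $\mathcal M_1(h_1e^{rs})$ is at least $c\|s\|_{L^2}^2$ for $0\leq r\leq1/\Sigma$. The first derivative vanishes at $r=0$ and is increasing. So $\mathcal M_1(h_t)\geq c\|s\|^2_{L^2}/\Sigma$. Together with \eqref{eq:upper} and \eqref{eq:supL2}, this gives $\Sigma\leq C\tau$.
\end{proof}

By \eqref{eq:sub}, the local expressions $\frac1{2\pi}\Delta\log|v_i|_{h_t}$ define a positive measure $\mu_{i,t}$ on $X$. Its total mass is $-\deg L_i$.

\begin{proposition}\label{prop:abelian}
Every sequence $t\to\infty$ has a subsequence along which
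$$-c_i(t)/\tau\to\gamma_i,\qquad\mu_{i,t}\rightharpoonup\sum_{p\in Z}\ell_{p,i}\delta_p,\qquad\hat h_t\to h(\ell)\ \text{ in }C^\infty_{\rm loc}(X\setminus Z)$$
for some $\gamma$ and $\ell$. These satisfy
\begin{equation}
\sum_p\ell_{p,i}=-\deg L_i,\qquad\sum_i\ell_{p,i}=\ord_p(v_1\wedge\dots\wedge v_n),\qquad\sum_i\gamma_i=0. \label{eq:sums}
\end{equation}
\end{proposition}

\begin{proof}
The decoupling used here is known from \cite{M}; we include a short derivation. Let $G$ be the Gram matrix of the unit vectors $v_i/|v_i|$, and consider on $X\setminus Z$ the function
$$q_t=-\tfrac12\log\det G=\sum_i\log|v_i|-\log|v_1\wedge\dots\wedge v_n|\geq0.$$
Since $\det h_t$ is flat, $\Delta q_t=2\pi\sum\mu_{i,t}\geq0$. The distance from $v_i$ to the span of the other $v_j$ is $|v_i|/\|\pi_{\{i\}}\|$, so $q_t\leq\sum\log\|\pi_{\{i\}}\|$. By Lemma \ref{lem:proj}, $q_t\leq C\sqrt{D(h_t)}$ on compact sets. By Proposition \ref{prop:apriori}, $q_t\to0$ in $L^1_{\rm loc}$, and hence locally uniformly, as $q_t$ is subharmonic.

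When $q_t$ is small, it is comparable to $|G-1|^2$. We have $\langle(f^*-\bar\lambda_i)v_i,v_j\rangle=(\bar\lambda_j-\bar\lambda_i)\langle v_i,v_j\rangle$. So \eqref{eq:sub} gives $\Delta q_t\geq ct^2q_t$ on compact sets, and the maximum principle gives $q_t\leq Ce^{-ct}$ on smaller ones.

By Proposition \ref{prop:apriori}, $|c_i(t)|\leq C\tau$. Pass to a subsequence along which $c_i(t)/\tau$ and $\mu_{i,t}$ converge. The limit measures are supported on $Z$, since $q_t\to0$. Then $\psi_{i,t}-c_i(t)$ converges in $L^1$ to the function $\psi_i$ defining $h(\ell)$. On a closed disc in $X\setminus Z$, we have $0\leq\Delta\log|v_i|\leq\Delta q_t$, so $\log|v_i|$ differs from a harmonic function by at most $\sup q_t$. Hence the convergence is locally uniform on $X\setminus Z$.

Thus the matrix of $\hat h_t$ in the frame $\{v_i\}$ converges locally uniformly, and its off-diagonal entries are exponentially small. It solves \eqref{eq:H2}. Interior estimates on discs of radius $1/t$ bound its $j$-th derivatives by $C_jt^j$. By interpolation, all derivatives of the off-diagonal entries are exponentially small. The diagonal part of \eqref{eq:H2} then shows the same for $\Delta\log|v_i|$. This proves the smooth convergence.

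The first identity in \eqref{eq:sums} is the total mass of $\mu_{i,t}$. Since $q_t\to0$ and $\det h_t$ is fixed, $\sum c_i(t)$ is bounded, and $\det h(\ell)$ is a constant multiple of $\det h_1$. This gives the other two.
\end{proof}

We fix such a subsequence and a point $p\in Z$. Let $\{|z|\leq r_*\}$ be a coordinate disc on which the $v_i$ are defined and which contains no other point of $Z$. Write $w_i=w_{p,i}(\gamma)$, and put
$$T=t\tau,\qquad r_0=0,\qquad r_k=T^{-1/u_k}\quad(1\leq k\leq m).$$
Using $T$ in place of $t$ will make the Higgs term of our model metric negligible, at the cost of errors of order $\log\tau$.

\begin{proposition}\label{prop:neck}
Along the subsequence, uniformly on $r_m\leq|z|\leq r_*$,
$$\log|v_i|_{h_t}=-\gamma_i\tau+w_i\log|z|+o(\tau).$$
Moreover, $\sum_iw_i=\ord_p(v_1\wedge\dots\wedge v_n)$.
\end{proposition}

\begin{proof}
Let $(x_1,\dots,x_m)$ be the minimiser of $J_\gamma$. Extend it to a path $x_u$, $u\geq0$, as follows. On $[u_{k-1},u_k]$, it is the geodesic from $x_{k-1}$ to $x_k$. For $u\geq u_m$, it is split by $\{v_i\}$, with $x_u(v_i)=w_i+u\gamma_i$. (Thus $x_k$ is the point of the path at time $u_k$.)

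Fix $\varepsilon>0$. Below, $C$ is independent of $\varepsilon$, while $C_\varepsilon$ and the terms $o(1)$ may depend on it. We put $N_k=z^{-u_k}M_k$, $\sigma=-\log|z|$ and $\sigma_k=-\log r_k$, and use the coordinate $\zeta=\log z$. The proof has five steps.

\medskip
\underline{Step 1}: We construct a model metric $\tilde h$. For $1\leq k\leq m$, Lemma \ref{lem:balance} gives a Hermitian form $H_k$ on the residual space $\gr_{x_k}V$, for which the blocks of $\mathcal P_k$ are orthogonal. Both $x_{k-1}$ and $x_k$ are direct sums over the blocks of $\mathcal P_{k-1}$. Apply Lemma \ref{lem:frame} in each of these blocks. We obtain a basis $\{e_j\}$ of $V$, adapted to $\mathcal P_{k-1}$, which splits $x_{k-1}$ and $x_k$, and whose reductions $\bar e_j$ are orthogonal for $H_{k-1}$ and for $H_k$. For $k=1$, only $H_1$ is involved, and we multiply the $e_j$ by powers of $z$ so that they form a holomorphic frame of $E$.

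On $r_{k-1}\leq|z|\leq r_k$, we declare this basis orthogonal, with
$$|e_j|_{\tilde h}=\beta_j\,|z|^{x_u(e_j)},\qquad u=(\log T)/\sigma.$$
Here $\log\beta_j$ is the affine function of $\sigma$ with $\beta_j=|\bar e_j|_{H_{k-1}}$ at $|z|=r_{k-1}$ and $\beta_j=|\bar e_j|_{H_k}$ at $|z|=r_k$. For $k=1$, we take $\beta_j=|\bar e_j|_{H_1}$ constant. On $r_m\leq|z|\leq r_*$, we declare the $v_i$ orthogonal, with
\begin{equation}
|v_i|_{\tilde h}=|\bar v_i|_{H_m}\,T^{-\gamma_i}|z|^{w_i}. \label{eq:outer}
\end{equation}
If $x_u(e_j)=a+u\xi$, then $|z|^{x_u(e_j)}=|z|^aT^{-\xi}$. So each piece is flat. On the central disc $a=0$, and $\tilde h$ is smooth at $z=0$.

We next estimate $D(\tilde h)$. It vanishes for $|z|\geq r_m$. The difference $M_{k-1}-M_k$ is a combination of the $\pi_S$, $S\in\mathcal P_k$, with coefficients of order at least $u_k$. Hence $x_k(M_{k-1})\geq u_k$. Also $x_{k-1}(M_{k-1})\geq u_{k-1}$, and in fact $x_0(M_0)\geq1$. For each entry of $M_{k-1}$ in the basis $\{e_j\}$, the quantity
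$$\ord(M_{k-1})_{jl}+x_u(e_j)-x_u(e_l)$$
is affine in $u$. So it is at least $u$ on $[u_{k-1},u_k]$, and at least $u+1-u/u_1$ if $k=1$. Note that $|z|^u=1/T$. Since the blocks of $\mathcal P_{k-1}$ are orthogonal, $D(\tilde h)\leq|M_{k-1}|^2$. We conclude that
\begin{equation}
t^2D(\tilde h)\leq C_\varepsilon\,\tau^{-2}\min(1,|z|^2/r_1^2). \label{eq:Dmodel}
\end{equation}

\medskip
\underline{Step 2}: We examine $\tilde h$ on the annulus $|\sigma-\sigma_k|\leq1$. A basis $\{e_j\}$ which splits $x_k$ gives a multivalued holomorphic frame $\{z^{-x_k(e_j)}e_j\}$ there. We use it to identify $E$ with $\gr_{x_k}V$, sending its members to the $\bar e_j$. As $t\to\infty$, two such identifications differ by $o(1)$, together with their derivatives. Likewise, an endomorphism $A$ with $x_k(A)\geq0$ becomes $\bar A+o(1)$. We use the identification given by the basis of the outer piece $|z|\geq r_k$. This basis is adapted to $\mathcal P_k$.

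Let $F^-$ and $F^+$ be the velocities with which the path leaves $x_k$ towards smaller and larger $u$. We regard them as $H_k$-self-adjoint endomorphisms, as in Appendix \ref{app:norms}. On either side, $\bar e_j$ is an eigenvector, with eigenvalue $\pm\frac d{du}x_u(e_j)$. We have $-\sigma(u-u_k)=u_k(\sigma-\sigma_k)$, and $\log\beta_j$ has slope $o(1)$. So the outer and inner pieces of $\tilde h$ converge smoothly to
\begin{equation}
H_k\exp\big(-2u_k|\sigma-\sigma_k|F^+\big)\quad\text{and}\quad H_k\exp\big(-2u_k|\sigma-\sigma_k|F^-\big) \label{eq:corner}
\end{equation}
respectively. The outer piece equals $H_k$ on the circle $\sigma=\sigma_k$, and the inner piece differs from it there by $o(1)$ in $C^2$. Extend this difference radially, multiply it by a fixed cut-off function of $\sigma-\sigma_k$, and use it to correct the inner piece.

After this correction, $\tilde h$ is continuous and piecewise smooth. The blocks of $\mathcal P_{k-1}$ remain orthogonal, so \eqref{eq:Dmodel} still holds. Away from the circles, $R(\tilde h)$ is $o(1)$ on these annuli and zero elsewhere. Write $h_t=\tilde he^s$. By \eqref{eq:first} and \eqref{eq:corner}, the jump of $\frac12\partial_\sigma|s|^2$ across $\sigma=\sigma_k$, in the direction of increasing $\sigma$, is
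\begin{equation}
2u_k\tr\big((F^++F^-)s\big)+o(1)|s|. \label{eq:jump}
\end{equation}

\medskip
\underline{Step 3}: We show that $h_t$ almost satisfies the constraints defining $\mathcal C_k$. Put
$$Y=\log\Big(|N_k|_{h_t}^2+\sum_{S\in\mathcal P_k}|\pi_S|_{h_t}^2\Big).$$
On $|\sigma-\sigma_k|\leq1$, Lemma \ref{lem:proj} applies to each $S\in\mathcal P_k$ with $\rho=c|z|^{u_k}$, which is comparable to $1/T$. So $Y\leq C+C\log(1+T^2D(h_t))$. The function $Y$ is subharmonic. Average it over a unit disc in the coordinate $\zeta$, and use Jensen's inequality and Proposition \ref{prop:apriori}. This gives
\begin{equation}
Y\leq C+C\log(1+C\tau^3)\leq C\log\tau\qquad\text{on }\sigma=\sigma_k. \label{eq:Y}
\end{equation}

\medskip
\underline{Step 4}: We bound \eqref{eq:jump} from below. At a point of the circle $\sigma=\sigma_k$, define
$$h'(v,v')=\sum_{S\in\mathcal P_k}h_t(\pi_Sv,\pi_Sv').$$
Then $n^{-1}h_t\leq h'\leq e^Yh_t$. Since $N_k$ preserves the blocks, $|N_k|^2_{h'}\leq ne^Y$. Write $h'=\tilde he^{s'}$. The endomorphism $s'$ preserves the blocks, and $|s-s'|\leq\dist(h_t,h')\leq C\log\tau$ by \eqref{eq:Y}.

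With adjoints taken in $\tilde h=H_k$, Lemma \ref{lem:balance} and $N_k=\bar N_k+o(1)$ give
$$\tr\big((F^++F^-)s'\big)\geq-(\varepsilon+o(1))|s'|-\tr\big([N_k,N_k^*]s'\big).$$
The last trace vanishes if $N_k=0$. Otherwise, \eqref{eq:logconv} and \eqref{eq:Y} give
$$\tr\big([N_k,N_k^*]s'\big)\leq|N_k|^2_{\tilde h}\log\frac{|N_k|^2_{h'}}{|N_k|^2_{\tilde h}}\leq C_\varepsilon\log\tau,$$
since $|N_k|_{\tilde h}\leq C_\varepsilon$ and $-a\log a\leq1$ for $a>0$. Therefore the jump \eqref{eq:jump} is at least
\begin{equation}
-(C\varepsilon+o(1))|s|-C_\varepsilon\log\tau. \label{eq:jump2}
\end{equation}

\medskip
\underline{Step 5}: We apply the maximum principle on $|z|\leq r_*$. Let $\Sigma$ be the supremum of $|s|$ on this disc. On the boundary, $|s|=o(\tau)$ by Proposition \ref{prop:abelian} and \eqref{eq:outer}. By Lemma \ref{lem:bochner} and \eqref{eq:jump2}, the distribution $-\frac12\Delta|s|^2$ is bounded above by the sum of two rotation-invariant measures. The first has the right-hand side of \eqref{eq:Dmodel} as its density. The second is supported on the annuli $|\sigma-\sigma_k|\leq1$, and has mass at most $(C\varepsilon+o(1))\Sigma+C_\varepsilon\log\tau$.

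The Dirichlet potential of the uniform probability measure on the circle $|z|=r$ is at most $\frac1{2\pi}\log(r_*/r)$. Since $\sigma_k\leq C\tau$, the potential of the first measure is at most $C_\varepsilon$, and we obtain
$$\Sigma^2\leq o(\tau^2)+C_\varepsilon+C\tau\big((C\varepsilon+o(1))\Sigma+C_\varepsilon\log\tau\big).$$
Hence $\limsup\Sigma/\tau\leq C\varepsilon$. In view of \eqref{eq:outer}, and as $\varepsilon$ is arbitrary, the first assertion follows.

For the second, compare the two norms of $v_1\wedge\dots\wedge v_n$ on $|z|=r_m$. For $h_t$, its logarithm is $\ord_p(v_1\wedge\dots\wedge v_n)\log r_m+O(1)$. For $\tilde h$, it is $\sum w_i\log r_m$ up to an error $C_\varepsilon$, because $\sum\gamma_i=0$. The two differ by at most $C\Sigma$. Divide by $\tau$, and let $t\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\noindent{\it Proof of Theorem \ref{th:sub}.}
By Proposition \ref{prop:abelian}, it remains to show that $\ell_{p,i}=w_i$. Let $a_i(\sigma)$ be the average of $\log|v_i|_{h_t}$ over $|z|=e^{-\sigma}$, and put $\sigma_*=-\log r_*$. By \eqref{eq:sub}, $a_i$ is convex. Also $a_i'(\sigma_*)=-\mu_{i,t}(\{|z|\leq r_*\})$, which tends to $-\ell_{p,i}$. Hence
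$$-\ell_{p,i}\leq\lim\frac{a_i(\sigma_m)-a_i(\sigma_*)}{\sigma_m-\sigma_*}=-w_i,$$
where the limit is computed by Proposition \ref{prop:neck}. So $\ell_{p,i}\geq w_i$ for all $i$. By \eqref{eq:sums} and Proposition \ref{prop:neck}, the two sides have the same sum over $i$. Therefore they are equal. \qed

\appendix

\section{The minimisation problem in the space of norms}\label{app:norms}

In this appendix, we prove the lemmas on norms used above.

\subsection{Existence and monotonicity}

We use the following facts from \cite{GI}, \cite{BT} and \cite{P}. The restriction of a norm to a subspace is a norm, and any two norms are split by a common basis. With the distance $d$, the norms form a complete CAT(0) space, the extended Bruhat--Tits building of $GL(V)$. A geodesic is affine in any basis which splits both of its end points. (The field $K$ is not complete, but passing to its completion changes neither the lattices nor the building.) We also use the following inequality for two geodesics $x^r$, $y^r$, $0\leq r\leq1$, in a CAT(0) space \cite[Cor.~2.1.3]{KS}:
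\begin{equation}
d(x^r,y^r)^2\leq(1-r)d(x^0,y^0)^2+r\,d(x^1,y^1)^2-r(1-r)\big(d(x^0,x^1)-d(y^0,y^1)\big)^2. \label{eq:quad}
\end{equation}

In a basis which splits $x$, we have $x(A)=\min_{j,l}(\ord A_{jl}+x(e_j)-x(e_l))$. So $x\mapsto x(A)$ is continuous and concave along geodesics, and each $\mathcal C_k$ is closed and convex. The conditions $x(\pi_S)\geq0$ say that $x$ is the direct sum of its restrictions to the blocks. Since $M_m=0$, the set $\mathcal C_m$ consists of the norms split by $\{v_i\}$. It is isometric to $\R^n$ by $x\mapsto(x(v_i))$, and it is contained in every $\mathcal C_k$.

\begin{lemma}\label{lem:convex}
The function $J_\gamma$ has a unique minimiser on $\mathcal C_1\times\dots\times\mathcal C_m$. For all $\gamma,\gamma'\in\R^n$,
$$|w_p(\gamma)-w_p(\gamma')|^2\leq-u_m\langle w_p(\gamma)-w_p(\gamma'),\gamma-\gamma'\rangle.$$
\end{lemma}

\begin{proof}
The function $J_\gamma$ is continuous. It is bounded below, as its last term grows at most linearly in $d(x_0,x_m)$. Let $x$ and $x'$ be two points of the product, joined by the geodesic $x^r$. Put $\delta_0=0$ and $\delta_k=d(x_k,x'_k)$. By \eqref{eq:quad} and the Cauchy--Schwarz inequality, for every $j$,
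$$(1-r)J_\gamma(x)+rJ_\gamma(x')-J_\gamma(x^r)\geq r(1-r)\sum_k\frac{(\delta_k-\delta_{k-1})^2}{2(u_k-u_{k-1})}\geq r(1-r)\frac{\delta_j^2}{2u_j}.$$
So every minimising sequence is Cauchy, which gives existence and uniqueness.

Now let $x$ and $x'$ minimise $J_\gamma$ and $J_{\gamma'}$, and put $y=(x_m(v_i)-x'_m(v_i))_i$. Letting $r\to0$ above gives $J_\gamma(x')-J_\gamma(x)\geq|y|^2/2u_m$. Adding the same inequality with the roles exchanged, we get $u_m\langle\gamma-\gamma',y\rangle\geq|y|^2$. Since $w_p(\gamma)-w_p(\gamma')=y-u_m(\gamma-\gamma')$, this is the stated inequality.
\end{proof}

\subsection{Residual spaces and the first variation}

The {\it residual space} of a norm $x$ is the $n$-dimensional graded complex vector space
$$\gr_xV=\bigoplus_{0\leq a<1}\{v\mid x(v)\geq a\}/\{v\mid x(v)>a\}.$$
The {\it reduction} $\bar v$ of $v\neq0$ is the class of $z^{-\lfloor x(v)\rfloor}v$. A basis splits $x$ if and only if its reductions form a basis of $\gr_xV$. An endomorphism $A$ with $x(A)\geq0$ induces a graded endomorphism $\bar A$ of $\gr_xV$.

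A basis $\{e_j\}$ which splits $x$ and real numbers $\xi_j$ define a ray $x^r$, $r\geq0$, split by the same basis, with $x^r(e_j)=x(e_j)+r\xi_j$. Its {\it velocity} is the graded filtration $F$ of $\gr_xV$ given by $F^a=\mathrm{span}\{\bar e_j\mid\xi_j\geq a\}$. Every graded filtration arises in this way.

\begin{lemma}\label{lem:germ}
Let $x^r$ and $y^r$ be rays from $x$ with velocities $F$ and $F'$, and let $x(A)\geq0$. Then $y^r(Av)\geq x^r(v)$ for all $v$ and all small $r$ if and only if $\bar AF^a\subset F'^a$ for all $a$.
\end{lemma}

\begin{proof}
Write $Ae_l=\sum_jA_{jl}e'_j$ in the bases defining the rays. The first condition says that
$$\big(\ord A_{jl}+x(e_j')-x(e_l)\big)+r(\xi_j'-\xi_l)\geq0$$
for all $j$, $l$ and small $r$. The first bracket is non-negative, and it vanishes exactly when $\bar A_{jl}\neq0$.
\end{proof}

Taking $A=1$, we see that the germ of a ray and its velocity determine each other. Two graded filtrations $F$, $F'$ have a common adapted homogeneous basis, with weights $\xi_j$, $\xi'_j$. We put $\langle F,F'\rangle=\sum\xi_j\xi_j'$. A lift of this basis splits both rays for small $r$, and $\langle F,F'\rangle$ is the Euclidean inner product of their velocities.

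Now let $(x_1,\dots,x_m)$ minimise $J_\gamma$, and fix $1\leq k\leq m$. Let $F^-$ and $F^+$ be the velocities at $x_k$, towards smaller and larger $u$, of the path $x_u$ in Proposition \ref{prop:neck}. As before, $N_k=z^{-u_k}M_k$, so that $x_k(N_k)\geq0$.

\begin{lemma}\label{lem:EL}
If a graded filtration $F$ of $\gr_{x_k}V$ is preserved by $\bar N_k$ and by all $\bar\pi_S$ with $S\in\mathcal P_k$, then $\langle F^-,F\rangle+\langle F^+,F\rangle\leq0$.
\end{lemma}

\begin{proof}
Let $x^r$ be a ray from $x_k$ with velocity $F$. By Lemma \ref{lem:germ}, $x^r\in\mathcal C_k$ for small $r$. Suppose that $F^-$ has a non-zero weight. Choose a point $y\neq x_k$ on the geodesic from $x_k$ to $x_{k-1}$, so close to $x_k$ that one basis splits $y$ and $x^r$ for all small $r$. Then
$$d(x^r,x_{k-1})\leq d(x^r,y)+d(y,x_{k-1})=d(x_k,x_{k-1})-r\langle F^-,F\rangle/|F^-|+O(r^2).$$
As $d(x_k,x_{k-1})=(u_k-u_{k-1})|F^-|$, replacing $x_k$ by $x^r$ changes the $k$-th term of $J_\gamma$ by at most $-r\langle F^-,F\rangle+O(r^2)$. This also holds if $x_{k-1}=x_k$. In the same way, the next term changes by at most $-r\langle F^+,F\rangle+O(r^2)$. For $k=m$, that term is the linear one, and $F^+$ has weights $\gamma_i$ in the basis $\{\bar v_i\}$. The claim follows from minimality.
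\end{proof}

\subsection{Hermitian forms on the residual spaces}

Given a Hermitian form $H$, we identify a filtration $F$ with the $H$-self-adjoint endomorphism whose eigenspaces with eigenvalue at least $a$ span $F^a$.

\begin{lemma}\label{lem:balance}
For each $\varepsilon>0$, there is a positive definite Hermitian form $H_k$ on $\gr_{x_k}V$ with the following properties. The homogeneous pieces are mutually orthogonal, and so are the images of the $\bar\pi_S$, $S\in\mathcal P_k$. For every self-adjoint $s$ which commutes with these $\bar\pi_S$,
$$\big|\tr\big((F^++F^-+[\bar N_k,\bar N_k^*])s\big)\big|\leq\varepsilon|s|.$$
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the symmetric space of forms with the stated orthogonality. For a filtration $F$ with adapted basis $\{\bar e_j\}$ and weights $\xi_1\geq\dots\geq\xi_n$, put $\xi_{n+1}=0$ and
$$b_F(H)=\sum_{j=1}^n(\xi_j-\xi_{j+1})\log|\bar e_1\wedge\dots\wedge\bar e_j|_H^2.$$
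A change of adapted basis adds a constant to $b_F$. This function is convex, since the terms with $j<n$ are convex and the last one is affine. Its derivative along $He^{rs}$ is $\tr(Fs)$. Using a basis adapted to both $F$ and another filtration $F'$, we find
$$b_F(He^{-rF'})=-r\langle F,F'\rangle+O(1)\qquad\text{as }r\to\infty.$$

Consider the convex function $\Phi=b_{F^+}+b_{F^-}+|\bar N_k|^2$ on $\mathcal H$. A geodesic ray in $\mathcal H$ has the form $He^{-rF'}$, where $F'$ is graded and preserved by the $\bar\pi_S$. If $\bar N_k$ does not preserve the filtration $F'$, then $|\bar N_k|^2$ grows exponentially along the ray. If it does, then $\Phi$ has non-negative asymptotic slope by Lemma \ref{lem:EL}. Hence, for fixed $H_*\in\mathcal H$, the convex function $\Phi+\varepsilon(1+\dist(H_*,\cdot)^2)^{1/2}$ tends to infinity along every ray. So it attains its minimum, at some $H_k$, and there $|\nabla\Phi|\leq\varepsilon$.

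By \eqref{eq:logconv}, this is the required inequality for graded $s$. The endomorphism $F^++F^-+[\bar N_k,\bar N_k^*]$ is graded, so only the graded part of a general $s$ contributes to the trace.
\end{proof}

\begin{lemma}\label{lem:frame}
Let $x$ and $x'$ be norms on a $K$-vector space. Let $H$ and $H'$ be positive definite Hermitian forms on their residual spaces, for which the homogeneous pieces are orthogonal. Then some basis splits both $x$ and $x'$, and has reductions which are orthogonal for both $H$ and $H'$.
\end{lemma}

\begin{proof}
Start from a common splitting basis $\{e_j\}$, and put $\nu_j=x(e_j)$ and $\xi_j=x'(e_j)-\nu_j$. Suppose that $\nu_l-\nu_j\in\Z$ and $\xi_j>\xi_l$. Replacing $e_l$ by $e_l+az^{\nu_l-\nu_j}e_j$, with $a\in\mathbb C$, adds $a\bar e_j$ to its reduction for $x$, and does not change its reduction for $x'$. By the Gram--Schmidt process, we can thus arrange that $\bar e_j$ and $\bar e_l$ are $H$-orthogonal whenever $\xi_j\neq\xi_l$. Exchanging $x$ and $x'$, we arrange the same for $H'$, without changing the reductions for $x$.

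It remains to treat each group of indices with the same $\xi_j$ and the same $\nu_j$ modulo $\Z$. After multiplying the $e_j$ by powers of $z$, the $\nu_j$ in a group are equal. A constant linear change within the group then diagonalises $H$ and $H'$ simultaneously.
\end{proof}

\section{Examples}\label{app:ex}

In this appendix, we evaluate Definition \ref{def:w} in three cases. They are not used in the proofs.

\paragraph{One level.}
Suppose that $m=1$, that is, all the differences $\lambda_i-\lambda_j$ vanish to the same order. Then $w_p(0)$ is the nearest point to $x_0$ in $\mathcal C_1\cong\R^n$.

\paragraph{Rank two.}
Let $n=2$ and $l=\ord_p(v_1\wedge v_2)$. For $x_1=(y_1,y_2)\in\mathcal C_1$, one finds $d(x_0,x_1)^2=\max(y_1,y_2)^2+(l-\min(y_1,y_2))^2$. For $\gamma=(g,-g)$, this gives
$$w_{p,1}=\min\big(l,\max(0,\tfrac l2-u_1g)\big),\qquad w_{p,2}=l-w_{p,1}.$$
Thus \eqref{eq:deg} becomes a piecewise linear equation in one variable, as in \cite{M}.

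\paragraph{Rank three.}
Suppose that $E$ is generated near $p$ by $v_1$, $v_2$ and $z^{-1}(v_1+v_2+v_3)$, and that
$$\ord(\lambda_1-\lambda_3)=\ord(\lambda_2-\lambda_3)=u_1\geq2,\qquad\ord(\lambda_1-\lambda_2)=u_2>u_1.$$
Take $\gamma=0$, and put $\alpha=(2u_2-u_1)/(4u_2-u_1)$ and $\beta=u_1/(4u_2-u_1)$. Let $x_1$ be split by $(v_1+v_2,v_1,v_3)$ with values $(\alpha,\beta,\alpha)$, and let $x_2=(\frac{\alpha+\beta}2,\frac{\alpha+\beta}2,\alpha)\in\mathcal C_2$.

At $x_1$, a filtration $F$ as in Lemma \ref{lem:EL} is given by weights $(a,b,c)$ on the basis above. As $2\alpha+\beta=1$,
$$u_1\big(\langle F^-,F\rangle+\langle F^+,F\rangle\big)=(1-\alpha)\min(a,c)-\alpha\max(a,c)-\beta a\leq0.$$
At $x_2$, if $F$ has weights $(a_1,a_2,a_3)$, the corresponding sum is a negative multiple of $|a_1-a_2|$. By convexity and the first variation formula for the distance, $(x_1,x_2)$ is the minimiser. Hence
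$$w_p(0)=\frac1{4u_2-u_1}\,(u_2,\ u_2,\ 2u_2-u_1).$$
The nearest point to $x_0$ in $\mathcal C_2$ is $(\frac13,\frac13,\frac13)$, by symmetry. So from rank three on, $w_p(0)$ is not determined by the position of the eigenlines in $E$. It also depends on the orders of contact of the eigenvalues.

\end{document}
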